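\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ed}{\mathrm{ed}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Near}{\mathsf{Near}}
\newcommand{\Sum}{\mathsf{Sum}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\title{Approximate Online Pattern Matching in Poly-logarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a pattern of length $w$, let $T$ be a text of length $n$, and let $k_t$ be the least edit distance between $P$ and a substring of $T$ ending at position $t$. We approximate all the numbers $k_t$ within a poly-logarithmic factor, with no additive error, while spending poly-logarithmic time per text symbol.

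Offline, our algorithm computes a $(\log w)^{O(1)}$-approximation in time $n(\log n)^{O(1)}$. Online, it reports each estimate within $(\log n)^{O(1)}$ worst-case time of the arrival of the corresponding symbol. Previously, Chakraborty, Das and Kouck\'y obtained a constant factor with time polynomial in $w$ per symbol. Andoni and Onak obtained the factor $2^{O(\sqrt{\log w\log\log w})}$ with a time overhead of the same form.

The main tool is a sparse spanner for the edit distances among all substrings of a given length. It also gives a data structure, built in time $N(\log N)^{O(1)}$ for any string of length $N$, that estimates the edit distance of any two substrings within a factor $(\log N)^{O(\log\log N)}$ in poly-logarithmic time. All the algorithms are randomized and succeed with high probability.
\end{abstract}

\section{Introduction}

Searching a text for the places where it resembles a given pattern is a basic operation on sequences. Resemblance is usually measured by the \emph{edit distance} $\ed(x,y)$, which counts the fewest single-symbol insertions, deletions and substitutions that turn $x$ into $y$. For a pattern $P$ of length $w$ and a text $T$ of length $n$, let $k_t$ be the least edit distance between $P$ and a substring of $T$ that ends with the $t$-th symbol. The \emph{approximate pattern matching} problem asks for $k_1,\dots,k_n$. Dynamic programming finds these numbers in time $O(nw)$~\cite{Sel80}, and a strongly sub-quadratic algorithm would refute the Strong Exponential Time Hypothesis~\cite{BI15}.

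Call $\tilde k_1,\dots,\tilde k_n$ an \emph{$\alpha$-approximation} if $k_t\le\tilde k_t\le \alpha k_t$ for all $t$. Chakraborty, Das and Kouck\'y~\cite{CDK19} computed an $O(1)$-approximation in time $\tO(nw^{3/4})$. The fastest known algorithm with a sub-polynomial factor is that of Andoni and Onak~\cite[Section 4.2]{AO12}. Its factor is $2^{O(\sqrt{\log w\log\log w})}$, and so is its time per text symbol, up to a factor $\log n$. We reduce both quantities to poly-logarithms.

\begin{theorem}\label{thm:offline}
For some constant $c$, a randomized algorithm computes a $(\log w)^c$-approximation of $k_1,\dots,k_n$ in time $O(n\log n\cdot(\log w)^c)$, with probability at least $1-1/n^3$.
\end{theorem}

In the online problem the pattern and a bound $n$ on the length of the text are known in advance. The estimate of $k_t$ is due before symbol $t+1$ is read. The online algorithm of~\cite{CDK19} takes amortized time $\tO(w^{47/54})$ per symbol and has additive error $w^{8/9}$ on top of a constant factor. Our guarantee is purely multiplicative, and our time bound holds for every symbol.

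\begin{theorem}\label{thm:online}
For some constant $c$, a randomized online algorithm computes a $(\log w)^c$-approximation of $k_1,\dots,k_n$ with probability at least $1-1/n^3$. It takes worst-case time $O(\log n\cdot(\log w)^c)$ per symbol and space $O(w\log n\cdot(\log w)^c)$.
\end{theorem}

As far as we know, no earlier algorithm, even offline, achieves a factor $w^{o(1)}$ with poly-logarithmic time per symbol. In two respects~\cite{CDK19} remains stronger: its factor is constant, and its online algorithm uses sub-linear space besides the pattern. Our constant $c$ is large, and we have not tried to optimize it.

The proof also yields an edit distance oracle for the substrings of an arbitrary string.

\begin{theorem}\label{thm:oracle}
A string $S$ of length $N$ can be preprocessed in time $N(\log N)^{O(1)}$ so that, with high probability, the edit distance between any two substrings of $S$ can be approximated within a factor $(\log N)^{O(\log\log N)}$ in time $(\log N)^{O(1)}$. For fixed $0<\epsilon\le 1/2$, preprocessing time $O(N^{1+\epsilon})$ gives the factor $(\log N)^{O(\log(1/\epsilon))}$.
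\end{theorem}

A fast algorithm for one pair of strings does not give Theorem~\ref{thm:offline}. To find the matches of cost about $k$ one has to examine $w/k$ alignments for every $w$ text symbols, so each alignment can be given only $\tO(k)$ time. We therefore distinguish two kinds of patterns.

If $P$ has many distinct short substrings, exact matches of a few rare ones leave only $w^{\delta}$ candidate alignments, for a small constant $\delta$. We check each candidate by a test that runs in sub-linear time. If $P$ has few distinct short substrings, every alignment may be a good one. In that case the relevant part of the text also has few distinct short substrings, so we can spend polynomial time on each of them and build a spanner for their edit distances. We then lift the spanner to length $w$ in a constant number of rounds. Each round runs an expensive clustering procedure, but only on a polynomially small fraction of the positions. For large distances a regular grid of positions suffices. For small distances we select the positions using the periodic structure of the string.

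\subsection{Related work}

For the distance of two strings of length $N$, Andoni, Krauthgamer and Onak~\cite{AKO10} gave a $(\log N)^{O(1/\epsilon)}$-approximation in time $N^{1+\epsilon}$. Constant factors were reached in time $\tO(N^{12/7})$~\cite{CDGKS18} and then $N^{1+\epsilon}$~\cite{AN20}. Approximation schemes followed~\cite{MR26}, the latest with time $N^{1+o(1)}$~\cite{OAI26a}. Sub-linear tests with poly-logarithmic or sub-polynomial gap are given in~\cite{BCFN22,BCFK24} for distances below $N^{1/4}$ and $N^{1/2}$, respectively.

Exact pattern matching algorithms depend on a threshold $k$. Cole and Hariharan~\cite{CH02} find all $t$ with $k_t\le k$ in time $O(n+k^4n/w)$, which Kociumaka~\cite{Koc26} has reduced to $\tO(n+k^3n/w)$. Online, one can spend time $O(k)$ per symbol~\cite{CS10}, or time and space $\tO(k^2)$~\cite{BK23}.

We use several earlier ideas. Comparing strings through multisets of their substrings is due to Ostrovsky and Rabani~\cite{OR07}. Building a graph metric on substrings, one length after another, is due to Andoni and Onak~\cite{AO12} and is also used in~\cite{AN20}. The bound of~\cite{AO12} comes from an embedding into $\ell_1$ whose distortion is now known to be essentially optimal~\cite{OAI26b}, so our clustering has to depend on the data. Andoni and Nosatzki~\cite{AN25} used data-dependent embeddings to get a poly-logarithmic factor for nearest neighbor search under edit distance. Lemma~\ref{lem:cluster} is a statement of the same kind, and we prove the version we need directly. The test in Section~\ref{sec:test} combines the shift tree and precision sampling of~\cite{AKO10} with birthday sampling of both strings, which goes back to Batu et al.~\cite{BEK03}. Separating periodic from non-periodic strings is standard in exact algorithms~\cite{CH02,CKW20}, and we do it with synchronizing sets~\cite{KK19}. The passage from offline to online follows Clifford, Efremenko, Porat and Porat~\cite{CEPP08}.

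\section{Preliminaries}\label{sec:prel}

We index strings from zero and write $S[i,j)$ for the symbols at positions $i,\dots,j-1$. Symbols fit in a machine word, $4\le w\le n$, and $\log$ is binary. The notation $\tO$ and the phrase ``with high probability'' refer to the length of the strings at hand. Inputs shorter than a suitable constant are solved exactly.

\paragraph*{Weighted letters and alignments.}
Let $g$ be a power of two. A \emph{$g$-letter} is a tuple $a=(a_1,a_2,a_4,\dots,a_g)$. Substituting $b$ for $a$ costs
\[
\delta(a,b)=\sum_{\rho:\ a_\rho\ne b_\rho}\rho\ <\ 2g,
\]
and an insertion or deletion costs $g$. The resulting edit distance $\ed_g$ is an integer-valued metric, and $\ed_1=\ed$. An \emph{alignment} of $x$ with $y$ is a path from $(0,0)$ to $(|x|,|y|)$ in the usual grid graph. The \emph{displacement} of a vertex $(i,j)$ is $j-i$. A string may be extended arbitrarily on both sides when an index falls outside it.

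\begin{proposition}\label{prop:basic}\leavevmode
\begin{enumerate}
\item[(a)] $\ed_g(y[i,i+m),y[j,j+m))\le 2g|i-j|$.
\item[(b)] If an alignment goes from $(i,j)$ to $(i',j')$ at cost $\kappa$, then the two displacements differ by at most $\kappa/g$, and $\ed_g(x[i,i'),y[j,j+i'-i))\le2\kappa$.
\item[(c)] Let $|x|=|y|$. For every interval $I$ of positions, $\ed(x[I],y[I])\le\ed(x,y)$. If intervals $I_1,\dots,I_m$ cover all positions, then $\ed(x,y)\le\sum_a\ed(x[I_a],y[I_a])$.
\item[(d)] Let $x=x_0\cdots x_{m-1}$ consist of blocks of length $\lambda$, and let $\sigma_0,\dots,\sigma_m$ be integers with $\sigma_m=0$. Then
\[
\ed_g(x,y[0,m\lambda))\le\sum_{c<m}\ed_g\bigl(x_c,\,y[c\lambda+\sigma_c,(c+1)\lambda+\sigma_c)\bigr)+2g\sum_{c<m}|\sigma_c-\sigma_{c+1}|.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Moving an endpoint of a substring by one costs at most $g$, and only insertions and deletions change the displacement. This gives (a) and (b).

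For (c), cut an optimal alignment at the two ends of $I$. The displacement at the left cut is bounded by the cost before it, and the displacement at the right cut by the cost after it. These two costs pay for moving the endpoints in $y$ to those of $I$. The second assertion follows by trimming the cover to a partition.

For (d), suppose $x_0\cdots x_{c-1}$ has been turned into $y[\sigma_c,\sigma_c+c\lambda)$. Edit $x_c$ into the next $\lambda$ letters of $y$, and use (a) to move the start of the result from $\sigma_c$ to $\sigma_{c+1}$.
\end{proof}

Prefix $T$ with copies of a symbol $\#$ that does not occur in $P$. Let $K_t$ be the distance from $P$ to the $w$ symbols ending at the $t$-th symbol of $T$. Then
\begin{equation}\label{eq:window}
k_t\le K_t\le 2k_t .
\end{equation}
Indeed, erasing the symbols $\#$ does not increase the distance to $P$, and the length of the best match differs from $w$ by at most $k_t$ (as observed in~\cite{CDK19}).

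\paragraph*{Windows and spanners.}
Let $S$ have length $N$. Its substrings of length $L$ are its \emph{$L$-windows}, and we put
\[
D_L(u,v)=\ed(S[u,u+L),S[v,v+L)).
\]
An \emph{$\alpha$-spanner for length $L$} is a graph on $\{0,\dots,N-L\}$ with $\tO(N)$ edges and non-negative integer weights, in which the distance between any $u$ and $v$ lies between $D_L(u,v)$ and $\alpha D_L(u,v)$.

\paragraph*{Known tools.}
We use the following results.
\begin{enumerate}
\item[(T1)] After $\tO(N)$ preprocessing of $S$, one can decide in time $O(k^2)$ whether two substrings are at distance at most $k\ge1$, and if so compute the distance~\cite{LV88}. For any $L$, the $L$-windows can be grouped by equality in time $\tO(N)$~\cite{KMR72}.
\item[(T2)] Given $\rho\ge1$ and a graph with $N$ vertices, $M$ edges and non-negative integer weights, one can sample in time $\tO(N+M)$ a partition of the vertices with two properties. Vertices in one part are at distance less than $\rho$. Any $u,v$ are separated with probability $O(\log N)\cdot\dist(u,v)/\rho$~\cite{Bar96}.
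\item[(T3)] For $s\le N/2$ one can compute in time $\tO(N)$ an \emph{$s$-synchronizing set} $A\subseteq[0,N-2s]$ of size $O(N/s)$~\cite{KK19}. It is \emph{consistent}: whether $i\in A$ depends only on the string $S[i,i+2s)$. It is \emph{dense}: for $0\le i\le N-3s+1$, the set $A\cap[i,i+s)$ is empty if and only if $S[i,i+3s-1)$ has a period of at most $s/3$.
\item[(T4)] A string of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$~\cite{FW65}.
\end{enumerate}

\section{Offline approximate pattern matching}\label{sec:offline}

The algorithm rests on two lemmas, proved in Sections~\ref{sec:test} and~\ref{sec:spanner}.

\begin{lemma}\label{lem:test}
Fix $0<\epsilon\le1$. There are $G=(\log w)^{O(1/\epsilon)}$ and a randomized algorithm that, given random access to strings $x,y$ of length $w$ and an integer $1\le k\le w$, runs in time $\tO(w^{1+\epsilon}/k^{1/13})$. With high probability it accepts if $\ed(x,y)\le k$ and rejects if $\ed(x,y)>Gk$.
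\end{lemma}

\begin{lemma}\label{lem:spanner}
There is a constant $c_0$ such that the following holds. Let $S$ have length $N$ and at most $d$ distinct $\ell$-windows, where $(\log N)^{c_0}\le\ell\le N$. For any power of two $L\le N$ one can construct, in time $\tO(N+(d+\ell)\ell^5)$ and with high probability, an $\alpha$-spanner for length $L$ with
\[
\alpha=(\log N)^{O(1+\log(\log N/\log\ell))}.
\]
\end{lemma}

We first treat a text of length $2w$.

\begin{proposition}\label{prop:block}
Let $w$ be a power of two, $|P|=w$ and $|T|=2w$. For $0\le t\le w$ put $e_t=\ed(P,T[t,t+w))$. In worst-case time $\tO(w)$ one can compute numbers $\tilde e_t$ such that, with high probability, $e_t\le\tilde e_t\le(\log w)^{O(1)}e_t$ for all $t$.
\end{proposition}

The algorithm has three parameters. Let $\ell$ be the largest power of two not exceeding $w^{1/500}$, and let $d=w/\ell^5$ and $k_0=d/(16\ell)$. The algorithm collects a set of \emph{candidates} in $[0,w]$.

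\step{1} Make every multiple of $k_0$ a candidate. Group the $\ell$-windows of $P$ and $T$ by equality. If $P$ has at least $d$ distinct $\ell$-windows, perform Step 2. Otherwise perform Step 3.

\step{2} Call an $\ell$-window of $P$ \emph{rare} if it occurs at most $4\ell^5$ times in $T$. Sample $O(\log w)$ of the distinct rare windows uniformly. For each sample, let $i$ be its first position in $P$. For every position $j$ where it occurs in $T$, add the point of $[0,w]$ nearest to $j-i$ to the candidates.

\step{3} By one sweep, find the least and the greatest $t$ for which $T[t,t+w)$ has at most $2d$ distinct $\ell$-windows. If they exist, call them $t_1$ and $t_2$, and let $S$ be the concatenation of $P$ and $T[t_1,t_2+w)$. Apply Lemma~\ref{lem:spanner} to $S$ with $L=w$. Dijkstra's algorithm from vertex $0$ gives an estimate of $e_t$ for every $t\in[t_1,t_2]$.

\step{4} For each candidate $t'$, use (T1) to compute $e_{t'}$ if it is at most $\lceil w^{1/3}\rceil$. Otherwise apply Lemma~\ref{lem:test} with $\epsilon=1/80$ and every $k=2^i\lceil w^{1/3}\rceil\le w$. Take $Gk$ for the least accepted $k$, or $w$ if none is accepted. Call the result $\hat e_{t'}$.

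\step{5} Let $\tilde e_t$ be the smaller of $\min_{t'}(\hat e_{t'}+2|t-t'|)$ and the estimate from Step 3, if there is one. Two sweeps compute all these minima.

\begin{proof}[Proof of Proposition~\ref{prop:block}]
Assume that all subroutines succeed. Then $\hat e_{t'}$ approximates $e_{t'}$ from above within a factor $2G$. By Proposition~\ref{prop:basic}(a) we have $\tilde e_t\ge e_t$. If some candidate $t'$ satisfies $|t-t'|\le e_t$, then $e_{t'}\le3e_t$ and so $\tilde e_t=O(Ge_t)$. Step 1 supplies such a candidate when $e_t>k_0$.

Let $e_t\le k_0$. One edit affects at most $\ell$ windows of length $\ell$. So an optimal alignment matches all but $k_0\ell=d/16$ of the $\ell$-windows of either string exactly, with displacement at most $e_t$ in absolute value.

In Step 2, at most $2w/(4\ell^5)=d/2$ distinct windows are not rare, so at least $d/2$ are rare. The first occurrence of each sample is therefore matched exactly with probability at least $7/8$. With high probability some sample yields a candidate within $e_t$ of $t$.

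In Step 3, the string $T[t,t+w)$ has fewer than $2d$ distinct $\ell$-windows, so $t\in[t_1,t_2]$. The $w$-windows at $t_1$ and $t_2$ cover $T[t_1,t_2+w)$, so $S$ has at most $5d+2\ell=O(d)$ distinct $\ell$-windows. Since $\log|S|/\log\ell=O(1)$, the spanner has poly-logarithmic stretch and is built in time $\tO(w)$.

There are $\tO(\ell^6)$ candidates. Each costs $\tO(w^{1+1/80-1/39})\le \tO(w^{1-1/80})$ in Step 4. As $6/500<1/80$, the total time is $\tO(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:offline}]
Let $m=2^{\lfloor\log w\rfloor}$. The prefix and the suffix of $P$ of length $m$ cover $P$. By Proposition~\ref{prop:basic}(c), their distances to the corresponding text windows sum to a number between $K_t$ and $2K_t$. Cover the padded text by $O(n/m)$ overlapping pieces of length $2m$. Apply Proposition~\ref{prop:block} to each piece $O(\log n)$ times, for both the prefix and the suffix, and take medians. The theorem follows from~\eqref{eq:window}.
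\end{proof}

\section{Clustering short strings}\label{sec:cluster}

Both lemmas use a clustering procedure whose time is linear in the number of strings.

\begin{lemma}\label{lem:cluster}
Let $M,m,g\le N$. Given $M$ strings of $m$ $g$-letters and an integer $\tau\ge1$, one can partition the strings in time $Mm^5(\log N)^{O(1)}$ so that, for some $\beta=\beta(N)=O(\log^6N)$:
\begin{enumerate}
\item strings in the same part always satisfy $\ed_g(x,y)\le\beta\tau$;
\item any fixed pair with $\ed_g(x,y)\le\tau$ shares a part with probability at least $0.9$.
\end{enumerate}
\end{lemma}

We need a variant of the rounding scheme of Calinescu, Karloff and Rabani~\cite{CKR04}. Let $\mathcal D$ be a finite set of strings and $\rho\ge1$ an integer. Order $\mathcal D$ at random and choose $a\in\{0,\dots,\rho-1\}$ uniformly. The \emph{$\rho$-label} of a string $s$ is the first $c\in\mathcal D$ with $\ed_g(s,c)\le\dist(s,\mathcal D)+a$.

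\begin{claim}\label{cl:label}
Strings $s,s'$ at distance $e$ have different $\rho$-labels with probability at most $e(2+4\ln|\mathcal D|)/\rho$.
\end{claim}

\begin{proof}
Let $V(a)=\{c\in\mathcal D:\ed_g(s,c)\le\dist(s,\mathcal D)+a\}$. For $a\ge2e$, the corresponding set of $s'$ lies between $V(a-2e)$ and $V(a+2e)$. The labels agree if the first element of $V(a+2e)$ belongs to $V(a-2e)$. This fails with probability at most $\ln|V(a+2e)|-\ln|V(a-2e)|$. The sum of these bounds over $a$ telescopes to at most $4e\ln|\mathcal D|$. The case $a<2e$ has probability at most $2e/\rho$.
\end{proof}

We may assume $\tau<2gm$. Let $\hat m$ be the least power of two that is at least $2m$. Pad each string to length $\hat m$ with a letter $\#$ whose coordinates are all new, and regard it as cyclic. Its \emph{$L$-shingles} are its $\hat m$ cyclic substrings of length $L$. The \emph{scales} are the powers of two $\rho\le2g\hat m$. Put $\theta=\lceil c_1\tau\log^3N\rceil$ for a large constant $c_1$.

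The algorithm starts with a single part and refines the partition in rounds $L=1,2,4,\dots,\hat m$. After round $L$ each part has a \emph{codebook} of strings of length $L$. A round applies Steps 1--3 to each part, with fresh randomness.

\step{1} If $L>1$, let $\mathcal D$ consist of all concatenations of two words from the codebook of the part. For each scale $\rho$, give all $L$-shingles in the part their $\rho$-labels with respect to $\mathcal D$, using one order and one value $a$. If $L=1$, the $\rho$-label of a letter is the tuple of its coordinates with index at least $\rho$, and we set $\dist(\cdot,\mathcal D)=0$.

\step{2} Let $Z_\rho(x)$ be the set of pairs $(\lambda,i)$, $i\ge1$, such that at least $i$ shingles of $x$ have $\rho$-label $\lambda$. For each $\rho$, sample every possible pair independently with probability $p_\rho=\min(1,\rho/(L\theta))$. Two strings stay together if, for every $\rho$, their sets contain the same sampled pairs.

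\step{3} In each new part choose a member $z$. The new codebook consists of all labels of the shingles of $z$, at all scales. For $L=1$ it consists of the letters of $z$.

\step{4} After the last round, erase the letters $\#$ from the codewords of each part to obtain a set $\mathcal D^*$. Every unpadded string farther than $c_2\theta\log^3N$ from $\mathcal D^*$ becomes a singleton, where $c_2$ is a large constant. Split the other strings by their $\theta$-labels with respect to $\mathcal D^*$.

\subsection{Correctness of the clustering algorithm}

The first property follows from Step 4 and the triangle inequality. For the second, we first show that the rounds add their errors and do not multiply them.

\begin{claim}
With high probability no string is made a singleton in Step 4.
\end{claim}

\begin{proof}
With high probability, in every round and at every scale, any $x,z$ that stay together satisfy $|Z_\rho(x)\setminus Z_\rho(z)|=O(L\theta\log N/\rho)$. Otherwise a pair in the difference would have been sampled. Assume this event.

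Let $z$ be the member chosen in the new part of $x$, and let $\mathcal C$ be the new codebook. Call a shingle $s$ of $x$ \emph{$\rho$-missing} if no shingle of $z$ has its $\rho$-label. There are $O(L\theta\log N/\rho)$ such shingles. If $s$ is not $\rho$-missing, then $\dist(s,\mathcal C)\le\dist(s,\mathcal D)+\rho-1$. Applying this to the least such $\rho$ gives
\[
\dist(s,\mathcal C)\le\dist(s,\mathcal D)+\sum_{\rho:\ s\text{ is $\rho$-missing}}\rho .
\]
This also holds if $s$ is missing at all scales, because the sum then exceeds $2gL$.

Let $A_L=\frac1L\sum_s\dist(s,\mathcal C)$, summed over the $L$-shingles of $x$, and let $A_{1/2}=0$. Splitting each shingle into halves gives $\frac1L\sum_s\dist(s,\mathcal D)\le A_{L/2}$. Hence $A_L\le A_{L/2}+O(\theta\log^2N)$, and $A_{\hat m}=O(\theta\log^3N)$.

The number $A_{\hat m}$ is the average distance of a rotation of the padded string to the last codebook. At least half of the rotations have the form $\#^ix\#^j$, so one of these is within $2A_{\hat m}$ of a codeword. Erasing $\#$ from both strings does not increase $\ed_g$, since substituting $\#$ for another letter costs at least $g$. Thus $\dist(x,\mathcal D^*)\le2A_{\hat m}$.
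\end{proof}

Now let $\ed_g(x,y)\le\tau$, and repeat an optimal alignment of the padded strings periodically. Pair the $L$-shingle starting at each undeleted letter of $x$ with the shingle starting at its partner in $y$. Each step of the alignment is counted in $L$ shingles of $x$. By Proposition~\ref{prop:basic}(b), the distances of these pairs sum to at most $2L\tau$. At most $\tau/g$ shingles remain on each side, and we pair them arbitrarily at distance at most $2gL$ each. The total is at most $4L\tau$.

Suppose $x$ and $y$ share a part before round $L$. By Claim~\ref{cl:label}, or by the definition of $\delta$ when $L=1$, the symmetric difference of $Z_\rho(x)$ and $Z_\rho(y)$ has expected size $O(L\tau\log N/\rho)$. So scale $\rho$ separates the two strings with probability $O(\tau\log N/\theta)$. The same bound holds for the labels in Step 4. There are $O(\log^2N)$ pairs of a round and a scale, so a large $c_1$ gives the second property.

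\subsection{Time complexity of the clustering algorithm}

A codebook has $O(m\log N)$ words, so $|\mathcal D|=O(m^2\log^2N)$. In each round we compare the $O(m)$ shingles of a string with all of $\mathcal D$, at cost $O(m^2\log N)$ per comparison. In Step 2 we draw random bits only for pairs that occur. The total time is $Mm^5(\log N)^{O(1)}$, which proves Lemma~\ref{lem:cluster}.

\section{Testing one candidate}\label{sec:test}

We prove Lemma~\ref{lem:test}. The algorithm draws a random monotone circuit without looking at $x$ and $y$. The inputs of the circuit compare short windows, and so few windows occur that we can cluster all of them. In this section we set
\[
\ell=\lceil k^{1/13}\rceil,\qquad b=\lceil(\log w)^{4/\epsilon}\rceil,\qquad L_h=\ell b^h .
\]
Let $H$ be least with $L_H\ge w$. Pad both strings on both sides with one common symbol. By Proposition~\ref{prop:basic}(c), $\ed(x[0,L_H),y[0,L_H))$ equals the original distance. Put
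\[
\eta=\frac1{8H},\qquad Q=4b/\eta,\qquad R=\lceil c_3H^2\log w\rceil,\qquad A_h=2+hb/\eta,\qquad \mu(t)=\max(1,\lfloor\eta^2t/b\rfloor),
\]
where $c_3$ is a large constant. For every level $h<H$, repetition $\nu\in\{1,\dots,R\}$ and integer $J$, let $\xi(h,\nu,J)$ and $\zeta(h,\nu,J)$ be independent and uniform in $\{1/Q,2/Q,\dots,1\}$. They are drawn when first needed. The variable $u=\max(\xi,\zeta)^2$ satisfies
\begin{equation}\label{eq:u}
\min(z,1)-2/Q\le\Pr[u<z]\le z\qquad\text{for all }z\ge0 .
\end{equation}
So $u$ is nearly uniform, and it is small only when both $\xi$ and $\zeta$ are small.

Write $v_h(i,j)=\ed(x[i,i+L_h),y[j,j+L_h))$, where $i$ is a multiple of $L_h$. Each gate compares some $v_h(i,j)$ with a threshold $t$. Gates of the same type with equal parameters are identified. The output gate is $\Near(H,0,0,t_0)$ with $t_0=A_Hk$.
\begin{itemize}
\item $\Near(h,i,j,t)$ is the constant true if $t\ge L_h$. Otherwise it is an \emph{input gate} if $h=0$. For $h>0$ it is the OR of $\Sum(h,i,j',t)$ over the multiples $j'$ of $\mu(t)$ with $|j'-j|\le2\eta t$.
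\item $\Sum(h,i,j,t)$ has $bR$ inputs. With $L=L_{h-1}$, for $0\le c<b$ and $1\le\nu\le R$ they are
\[
\Near(h-1,\ i+cL,\ j+cL,\ 2t\,u_{\nu,c}),
\]
where $u_{\nu,c}=\max\bigl(\xi(h-1,\nu,i/L+c),\ \zeta(h-1,\nu,\lfloor j/L\rfloor+c)\bigr)^2$. The gate is true if at most $(1+2\eta)R/2$ of these inputs are false.
\end{itemize}

\step{1} Generate the circuit from the output gate. Collect the $\ell$-windows of $x$ and $y$ that occur in its input gates.

\step{2} For each power of two $\tau\le2\ell$, cluster the collected windows $O(\log w)$ times by Lemma~\ref{lem:cluster}, with $g=1$. An input gate with $t\ge1$ is true if its two windows share a part in some run for the least $\tau\ge t$. An input gate with $t<1$ is true if its windows are equal, which we determine by sorting.

\step{3} Evaluate the circuit, and accept if the output is true.

\subsection{Correctness of the test}

Fix an optimal alignment. Let $(i,\pi(i))$ be its first vertex with first coordinate $i$, and let $\kappa_h(i)$ be its cost between the vertices chosen for $i$ and $i+L_h$. Define
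\[
\Phi_h(i,j)=|j-\pi(i)|/\eta+A_h\kappa_h(i),\qquad M_h=2\beta(1+8\eta)^h .
\]

\begin{claim}
With high probability every gate $\Near(h,i,j,t)$ is true if $\Phi_h(i,j)\le t$, and false if $v_h(i,j)>M_ht$.
\end{claim}

\begin{proof}
For a gate $\Sum(h,i,j,t)$, abbreviate $\Phi^c=\Phi_{h-1}(i+cL,j+cL)$ and $v^c=v_{h-1}(i+cL,j+cL)$. Consider two statements.
\begin{enumerate}
\item[(i)] If $\sum_c\Phi^c\le(1+\eta)t$, then at most $(1+2\eta)R/2$ pairs $(\nu,c)$ have $\Phi^c>2tu_{\nu,c}$.
\item[(ii)] If $\sum_cv^c>(1+4\eta)M_{h-1}t$, then more than $(1+2\eta)R/2$ pairs have $v^c>2tu_{\nu,c}M_{h-1}$.
\end{enumerate}
The set of gates of level $h$ depends only on the variables of levels at least $h$. Given these variables, the $u_{\nu,c}$ of one gate are independent. By~\eqref{eq:u}, the expected count is at most $(1+\eta)R/2$ in (i), and at least $(1+3\eta)R/2$ in (ii). By the Chernoff bound each statement fails with probability $\exp(-\Omega(\eta^2R))$. The circuit has depth $2H$ and fan-in at most $b^2$, so it always has $w^{O(1)}$ gates. Hence with high probability (i) and (ii) hold everywhere.

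We now use induction on $h$. Constant gates satisfy the claim because $v_h\le L_h$. Input gates satisfy it with high probability by Lemma~\ref{lem:cluster}, since $v_0\le\Phi_0$ by Proposition~\ref{prop:basic}(a,b).

Let $h>0$ and $\Phi_h(i,j)\le t$. Round $\pi(i)$ down to a multiple $j'$ of $\mu(t)$. Then $|j'-\pi(i)|\le\eta^2t/b$ and $|j'-j|\le2\eta t$. For every $c$ we have $|j'+cL-\pi(i+cL)|\le\eta^2t/b+\kappa_h(i)$. So for the gate $\Sum(h,i,j',t)$,
\[
\sum_c\Phi^c\le\eta t+(b/\eta+A_{h-1})\kappa_h(i)\le(1+\eta)t .
\]
By (i) and induction this gate is true, and so is $\Near(h,i,j,t)$.

Conversely, suppose an input $\Sum(h,i,j',t)$ of $\Near(h,i,j,t)$ is true. By (ii) and induction, $v_h(i,j')\le\sum_cv^c\le(1+4\eta)M_{h-1}t$. Proposition~\ref{prop:basic}(a) gives $v_h(i,j)\le v_h(i,j')+4\eta t\le M_ht$.
\end{proof}

At the output gate $\Phi_H(0,0)\le A_H\ed(x,y)$. The test is therefore correct with $G=M_HA_H=O(\beta bH^2)$.

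\subsection{Time complexity of the test}

Put $Z=(8R(1+\ln Q)^2)^H$. For large $w$ we have $Z\le(\log w)^{4H}\le b^{\epsilon H}=\tO(w^\epsilon)$.

\begin{claim}
In expectation the circuit has size $\tO(Zw/\ell)$, and Step 1 collects $\tO(Zw\sqrt{\ell/k})$ windows.
\end{claim}

\begin{proof}
Consider a path from the output to a gate $\Near(h,i,j,t)$. For each level $a$ with $h\le a<H$, record the repetition by which the path enters level $a$. Also record $J_a=\lfloor j_a/L_a\rfloor$, where $j_a$ is the third parameter of the $\Near$ gate at that level. Call this record the \emph{trail}. Since $j_a-2L_{a+1}<j_{a+1}<j_a+L_{a+1}$, the value $J_a$ leaves at most four choices for $J_{a+1}$. So each $J_h$ has a fixed set of at most $(4R)^H$ possible trails.

The index $i$ and the trail determine which variables the path uses, and $t=t_0\prod2\max(\xi,\zeta)^2$. We have $\E[1/\xi]=\E[1/\zeta]\le1+\ln Q$ and $\max(\xi,\zeta)^2\ge\xi\zeta$. Hence $\E[1/t]\le(1+\ln Q)^{2H}/t_0$ for fixed $i$ and a fixed trail.

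Let $K=2^Ht_0$. Every gate has $t\le K$ and $|j-i|\le2\eta HK\le K$. For fixed $i$ there are thus $O(K/L_h+1)$ choices of $J_h$. For fixed $i$ and a fixed trail, the $\Sum$ gates of level $h$ have $t\le\min(K,L_h)$. Their third parameters are multiples of $\mu(t)$ in an interval of length $O(\min(K,L_h))$. So they number $O(\min(K,L_h)\cdot b/(\eta^2t))$. Summing over trails and over $i$, the expected number of $\Sum$ gates of level $h$ is $O((L_H/L_h)\cdot Zb/\eta^2)$. The fan-in is poly-logarithmic, and the first bound follows.

An input gate has $t<\ell$. As $t_0\ge k$, this requires both $\prod\xi<\sqrt{\ell/k}$ and $\prod\zeta<\sqrt{\ell/k}$. By Markov's inequality for the reciprocal, each event has probability at most $(1+\ln Q)^H\sqrt{\ell/k}$. A window of $x$ has $R^H$ possible products $\prod\xi$. A window of $y$ has at most $(4R)^H$ possible products $\prod\zeta$. All windows start in $[-L_H,2L_H]$, and the second bound follows.
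\end{proof}

If either quantity exceeds four times its bound, we abandon the circuit and draw a new one, at most $O(\log w)$ times. With high probability some attempt is completed, and (i) and (ii) hold in all attempts. The worst-case time is $\tO(Zw/\ell+Zw\sqrt{\ell/k}\cdot\ell^5)=\tO(w^{1+\epsilon}/k^{1/13})$. This proves Lemma~\ref{lem:test}.

\section{A spanner for all windows}\label{sec:spanner}

Lemma~\ref{lem:spanner} follows by iterating the next lemma.

\begin{lemma}\label{lem:lift}
Let $B\ge4$ and $L\ge B^{140}$ be powers of two with $BL\le N$, and let $\alpha\le B$. From an $\alpha$-spanner for length $L$ one can construct, in time $\tO(N)$ and with high probability, an $O(\alpha\log^8N)$-spanner for length $BL$ with $O(N\log^2N)$ edges.
\end{lemma}

We keep these assumptions until Lemma~\ref{lem:lift} is proved, and put $r=B^{20}$, so that $L\ge r^7$. Applying (T2) to the given spanner yields, for each power of two $\rho$, a random labeling $f_\rho$ of the positions with
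\begin{equation}\label{eq:f}
f_\rho(p)=f_\rho(q)\ \Longrightarrow\ D_L(p,q)<\rho,\qquad
\Pr[f_\rho(p)\ne f_\rho(q)]=O(\alpha\log N)\cdot D_L(p,q)/\rho .
\end{equation}
For $\rho>L$ we take $f_\rho$ constant.

\subsection{Clustering a few long windows}

We encode a long window by a string whose length is polynomial in $B$ and $\log N$. The encoding preserves distances near one threshold, however small that threshold is compared with $L$.

\begin{lemma}\label{lem:few}
Let $\Lambda$ be a multiple of $L$ with $2L\le\Lambda\le BL$, let $\tau$ be a power of two, and let $U\subseteq[0,N-\Lambda]$. In time $\tO(N+r|U|)$ one can partition $U$ so that positions in the same part satisfy $D_\Lambda(u,v)=O(\alpha\tau\log^8N)$, and any fixed pair with $D_\Lambda(u,v)\le\tau$ shares a part with probability at least $2/3$.
\end{lemma}

\begin{proof}
We may assume $\tau\le\Lambda$. Let $K=\lceil c_4\alpha\tau\log^2N\rceil$ for a large constant $c_4$, and let $\Gamma$ be the least power of two above $2\beta K$. Put
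\[
\gamma=\max(1,\tau/B),\qquad \Delta=\min(L,B\Gamma),\qquad m=\Lambda/L-1 .
\]
Draw the labelings $f_\rho$. Give each position $p$ the $\Delta$-letter $\langle p\rangle$ whose coordinate $\rho$ is $f_\rho(p)$ for $\rho\le\Gamma$ and is constant for $\rho>\Gamma$. By~\eqref{eq:f},
\begin{equation}\label{eq:letter}
\min(D_L(p,q),\Gamma)\le\delta(\langle p\rangle,\langle q\rangle)<2\min(\Gamma,\Delta),\qquad
\E\,\delta(\langle p\rangle,\langle q\rangle)=O(\alpha\log^2N)D_L(p,q).
\end{equation}
For $u\in U$ form a string $X_u$ of $m$ blocks. Block $c$ lists the letters $\langle u+cL+s\rangle$ for $s=0,\gamma,2\gamma,\dots,\Delta-\gamma$. We refer to such a letter as $(c,s)$. The length of $X_u$ is at most $B^3\Gamma/\tau=\tO(B^4)$.

Cluster the strings $X_u$ by Lemma~\ref{lem:cluster}, with $g=\Delta$ and threshold $K\Delta/\gamma$. Then split each part by the two \emph{end labels} $f_\Gamma(u)$ and $f_\Gamma(u+\Lambda-L)$. This takes time $\tO(N+B^{20}|U|)$.

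\smallskip\noindent\emph{Close windows stay together.}
Let $D_\Lambda(u,v)\le\tau$ and fix an optimal alignment of the two windows. For each $c$ take its first vertex with first coordinate $cL$. For $c<m$ let $\sigma_c$ be the displacement of this vertex, rounded towards zero to a multiple of $\gamma$, and let $\sigma_m=0$. Then $|\sigma_c|\le\tau$, and $\sum_c|\sigma_c-\sigma_{c+1}|\le\tau+2B(\gamma-1)\le3\tau$. Let $\kappa_c$ be the cost between the vertices for $cL$ and $(c+2)L$. Proposition~\ref{prop:basic}(a--c) gives, for $0\le s<L$,
\[
D_L(u+cL+s,\ v+cL+s+\sigma_c)\le2\kappa_c+2(\gamma-1).
\]
The right-hand sides sum over $c$ to at most $6\tau$.

Apply Proposition~\ref{prop:basic}(d) to $X_u$ and $X_v$ with shifts $\sigma_c/\gamma$, and compare the blocks letter by letter. The shifts cost at most $6\tau\Delta/\gamma$. The letter $(c,s)$ of $X_u$ meets $\langle v+cL+s+\sigma_c\rangle$, with the following exceptions.
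\begin{itemize}
\item If $\Delta=L$, the blocks are contiguous, and only the $2\tau/\gamma$ letters nearest to the ends of $X_u$ can be exceptions. Each costs less than $2\Delta$.
\item If $\Delta=B\Gamma<L$, each block has at most $\tau/\gamma$ exceptions. Each costs less than $2\Gamma$, if we extend $X_v$ by its own letters.
\end{itemize}
So the exceptions cost at most $4\tau\Delta/\gamma$. By~\eqref{eq:letter}, $\E\,\ed_\Delta(X_u,X_v)=O(\alpha\tau\log^2N)\cdot\Delta/\gamma$. For large $c_4$ this distance is at most $K\Delta/\gamma$ with probability at least $0.9$. The clustering then separates the pair with probability at most $0.1$. The end labels differ with probability at most $0.1$, by~\eqref{eq:f} and Proposition~\ref{prop:basic}(c).

\smallskip\noindent\emph{Parts have small diameter.}
If $u$ and $v$ share a part, some alignment of $X_u$ with $X_v$ costs at most $\beta K\Delta/\gamma$. It has at most $\beta K/\gamma$ insertions and deletions. Charge each letter of $X_u$ the cost of the step that consumes it. By averaging, there is an $s$ for which the letters $(0,s),\dots,(m-1,s)$ have total charge at most $2\beta K<\Gamma$. If $\Delta<L$, we can also require $\Delta/4\le s<3\Delta/4$.

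Let $\sigma_c$ be $\gamma$ times the displacement just before $(c,s)$ is consumed, and let $\sigma_m=0$. Then $|\sigma_c|\le\beta K$ and $\sum_c|\sigma_c-\sigma_{c+1}|\le\beta K$. We claim that the charge of $(c,s)$ is at least $D_L(u+cL+s,v+cL+s+\sigma_c)$.

If the letter is deleted, its charge is $\Delta$. This is less than $\Gamma$, which forces $\Delta=L$, and the claim holds. Otherwise its partner is $\langle v+cL+s+\sigma_c\rangle$. For $\Delta=L$ this holds because the blocks are contiguous, and for $\Delta<L$ because $|\sigma_c|<\Delta/4$. The claim then follows from~\eqref{eq:letter}, since the charge is less than $\Gamma$.

Proposition~\ref{prop:basic}(d) now gives $D_{mL}(u+s,v+s)\le4\beta K$. The interval $[s,s+mL)$ and the two end intervals of length $L$ cover $[0,\Lambda)$. As the end labels agree, $D_\Lambda(u,v)\le4\beta K+2\Gamma=O(\alpha\tau\log^8N)$.
\end{proof}

\subsection{Portals for small distances}

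For $\tau\ge r$ we can afford to apply Lemma~\ref{lem:few} to all multiples of $\tau$. For smaller $\tau$ there are too many of them. We route these windows through a sparse set $U$ of \emph{portals}.

\begin{lemma}\label{lem:portal}
Let $\tau<r$ be a power of two, $e=8\tau$ and $\Lambda=(B-2)L$. In time $\tO(N)$ one can compute:
\begin{itemize}
\item a set $U$ of $O(N/r)$ positions;
\item a partial map $\varphi$ into $U$ with $D_\Lambda(p,\varphi(p))\le4e$;
\item for each multiple $u\le N-BL$ of $\tau$, a set $F(u)\subseteq[0,L]$ of $O(e)$ offsets such that $\varphi$ is defined on $u+F(u)$.
\end{itemize}
If $u,v$ are two such multiples and $D_{BL}(u,v)\le e$, then $F(u)\cap F(v)\ne\emptyset$.
\end{lemma}

Put $r_1=4r\ge e$, $r_2=r^3$ and $r_3=r^5$, and let $A$ be an $r_2$-synchronizing set of $S$. Write $W_u=S[u,u+BL)$. The \emph{anchors} of $W_u$ are the offsets $a\in[0,BL-2r_2]$ with $u+a\in A$. A multiple of $r_2$ in $[0,BL]$ is \emph{active} for $W_u$ if it is within $2r_2$ of an anchor. The window is \emph{sparse} if it has at most $32e$ active points. To \emph{publish} an offset $o\in[0,BL]$ means to add $o\bmod L$ to $F(u)$, add $p=u+(o\bmod L)$ to $U$, and set $\varphi(p)=p$.

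\step{1} For each of the first $32e$ active points $z$ of $W_u$, take the last anchor before $z$ and the first anchor at or after $z$, if they exist. Publish the multiples of $r_1$ within distance $r_1$ of these anchors.

\step{2} If $W_u$ is sparse, publish the multiples of $r_3$ within distance $r_3$ of its active points.

\step{3} For each multiple $z$ of $r_3$ in $[0,N]$, let $\bar z$ be $z$ rounded down to a multiple of $L/2$. Use (T1) to look for $p_0\in[z,z+r_2)$ with $D_{\Lambda+2r_3}(p_0,\bar z)\le4e$, where both windows lie in $S$. If one is found, set $\varphi(p)=\bar z+p-p_0$ for all $p\in[z+r_2,z+r_2+r_3)$ at which $\varphi$ is still undefined, and add these values to $U$. Finally, add $L$ to $F(u)$ whenever $\varphi(u+L)$ is defined.

\begin{proof}[Proof of Lemma~\ref{lem:portal}]
The bound on $D_\Lambda(p,\varphi(p))$ follows from Proposition~\ref{prop:basic}(c). With predecessor and successor tables for $A$, Steps 1 and 2 take time $O(e)$ for each of $O(N/\tau)$ windows. Step 3 takes time $O((N/r_3)\,r_2e^2+N)=O(N)$.

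\smallskip\noindent\emph{The size of $U$.}
A published portal has the form $u+o-cL$ with $0\le c\le B$. In Step 1 the position $u+o$ is within $r_1$ of $A$, which gives $O(Br_1N/r_2)=O(N/r)$ portals.

For Step 2, the union of the ranges $[u,u+BL-2r_2]$ of the sparse windows is covered by $O(N/(BL))$ of these ranges. In each of them, $A$ is covered by $O(e)$ intervals of length $O(r_2)$. Every $u+o$ published in Step 2 is within $2r_3$ of one of these intervals. This gives $O(er_3N/L)=O(N/r)$ portals.

In Step 3 every portal is within $2r_3$ of a multiple of $L/2$, which gives $O(r_3N/L)$ portals.

\smallskip\noindent\emph{A common offset.}
Fix an alignment of $W_u$ with $W_v$ of cost at most $e$. Let $\mathcal E$ consist of $0$, $BL$ and the first coordinates of the vertices where its edits start. Then $|\mathcal E|\le e+2$. If an interval $[i,j]\subseteq[0,BL]$ avoids $\mathcal E$, then $W_u[i,j)=W_v[i+\sigma,j+\sigma)$ for some $|\sigma|\le e$. At most $25(e+2)$ multiples of $r_2$ lie within $12r_2$ of $\mathcal E$, and $25(e+2)+2\le32e$ because $e\ge8$. We distinguish three cases.

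\smallskip\noindent\emph{Case 1: some anchor of $W_u$ or $W_v$ is farther than $10r_2$ from $\mathcal E$.}
Let $a$ be the least such anchor. By consistency there is a $\sigma$ with $|\sigma|\le e$ such that, for $|i-a|\le8r_2$, the offset $i$ is an anchor of $W_u$ exactly when $i+\sigma$ is an anchor of $W_v$. In particular, both windows have an anchor within $e$ of $a$.

Let $z$ be the largest multiple of $r_2$ with $z\le a-e$. It is active for both windows. By the minimality of $a$, an earlier active point of either window is within $12r_2$ of $\mathcal E$ or equals $z-r_2$. So both windows treat $z$ in Step 1.

By symmetry assume $\sigma\ge0$. If $W_u$ has no anchor in $[z-\sigma,z)$, then the first anchors at or after $z$ in the two windows differ by $\sigma\le r_1$. Some multiple of $r_1$ is within $r_1$ of both, and both windows publish it. Otherwise $W_u$ has an anchor in $[z-\sigma,z)$ and $W_v$ has one in $[z,z+\sigma)$. Then both publish $z$.

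\smallskip
In the remaining cases all anchors are within $10r_2$ of $\mathcal E$, so both windows are sparse.

\smallskip\noindent\emph{Case 2: an anchor of $W_u$ is within $r_3/2$ of an anchor of $W_v$.}
The windows then have active points within $r_3$ of each other. They publish a common multiple of $r_3$ in Step 2.

\smallskip\noindent\emph{Case 3: anchors of different windows are more than $r_3/2$ apart.}
We show that both windows are close to one periodic string. List the anchors of both windows in increasing order. Suppose two consecutive anchors belong to different windows. Since $r_3/2>(e+3)(10r_2+2)$, there is a point $c$ between them such that $[c-5r_2,c+5r_2]$ contains no anchor and no point of $\mathcal E$. Cut the alignment at one such point in each of these gaps. In every resulting segment, at least one of the two windows has no anchor. Concatenate these anchor-free pieces into a string $Y$. Each piece of $Y$ equals the corresponding piece of one of the windows, so $\ed(W_u,Y)\le e$ and $\ed(W_v,Y)\le e$.

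The two windows agree around every cut. So each substring of $Y$ of length $3r_2-1$ occurs in an anchor-free stretch of one of them. By density it has a period of at most $r_2/3$. By (T4), consecutive such substrings have the same shortest period. Hence $Y$ has a period $q\le r_2/3$. Extend or truncate $Y$ periodically to a string $Y'$ of length $BL$, which is within $2e$ of both windows.

Let $z$ be the multiple of $r_3$ with $u+L\in[z+r_2,z+r_2+r_3)$. Choose $p_0\in[z,z+r_2)$ with $p_0\equiv\bar z\pmod q$. Both $p_0$ and $\bar z$ lie in $[u,u+L]$, so their windows of length $\Lambda+2r_3$ lie inside $W_u$. The corresponding substrings of $Y'$ are equal. Proposition~\ref{prop:basic}(c) gives $D_{\Lambda+2r_3}(p_0,\bar z)\le4e$. The search in Step 3 therefore succeeds, and $L\in F(u)$. The same argument gives $L\in F(v)$.
\end{proof}

\subsection{Construction of the spanner}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
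For each power of two $\tau\le BL$ we form \emph{groups} of multiples of $\tau$. The groups have total size $O(N)$ and $D_{BL}$-diameter at most $\alpha'\tau$, for some $\alpha'=O(\alpha\log^8N)$. Any two multiples at distance at most $e=8\tau$ share a group with probability at least $1/2$.

For $\tau\ge r$, apply Lemma~\ref{lem:few} to all multiples of $\tau$, with $\Lambda=BL$ and threshold $e$.

For $\tau<r$, apply Lemma~\ref{lem:portal}. Partition the portals by Lemma~\ref{lem:few}, with $\Lambda=(B-2)L$ and threshold $16e$. Draw $f_\rho$ for a power of two $\rho=\Theta(\alpha e\log N)$ with a large constant. For every $o\in F(u)$, give $u$ the \emph{key}
\[
\bigl(o,\ \text{the part of }\varphi(u+o),\ f_\rho(u),\ f_\rho(u+(B-2)L),\ f_\rho(u+(B-1)L)\bigr).
\]
Each key defines a group. If $u$ and $v$ share a key, then $D_\Lambda(u+o,v+o)=O(\alpha e\log^8N)$. The interval $[o,o+\Lambda)$ and the three labeled intervals cover $[0,BL)$, so the diameter bound follows from Proposition~\ref{prop:basic}(c).

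Conversely, let $D_{BL}(u,v)\le e$ and take $o\in F(u)\cap F(v)$. The portals $\varphi(u+o)$ and $\varphi(v+o)$ are at distance at most $9e$, so they share a part with probability at least $2/3$. The three labels all agree with probability at least $5/6$. So $u$ and $v$ share a key with probability at least $1/2$.

In both cases the time is $\tO(N)$. Repeat the construction $O(\log N)$ times for each $\tau$, and connect every group by a star with edges of weight $\lceil\alpha'\tau\rceil$. Add an edge of weight $2$ between consecutive positions, and connect each class of equal $BL$-windows by a star of weight $0$.

No edge is lighter than the distance of its endpoints, so graph distances are at least $D_{BL}$. Suppose $\tau/2<D_{BL}(u,v)\le\tau$. Round $u$ and $v$ down to multiples of $\tau$. The rounded positions are at distance at most $5\tau$, so with high probability they share a group. The graph distance of $u$ and $v$ is then $O(\alpha'\tau)$.
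\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spanner}]
We use recursion on $L$. If $L\le\ell$, there are at most $d+\ell$ distinct $L$-windows. Cluster one representative of each by Lemma~\ref{lem:cluster}, $O(\log N)$ times for every power of two $\tau\le L$. Connect each part by a star of weight $\lceil\beta\tau\rceil$, and connect equal windows at weight $0$. With high probability this is an $O(\beta)$-spanner, built in time $\tO(N+(d+\ell)\ell^5)$.

If $L>\ell$, let $B=2^{\lfloor(\log L)/141\rfloor}$. Build a spanner for length $L/B\ge B^{140}$ and apply Lemma~\ref{lem:lift}. Each recursive call multiplies $\log L$ by at most $1-1/282$. For $L=\ell^x$ the depth is thus $O(1+\log x)$, and the stretch is $(\log N)^{O(1+\log x)}$. Since $B\ge\frac12(\log N)^{c_0x/141}$, a large $c_0$ ensures $B\ge4$ and $\alpha\le B$ in every call.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
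Apply Lemma~\ref{lem:spanner} for every power of two $L\le N$, with $d=N$ and with $\ell=\lceil(\log N)^{c_0}\rceil$ or $\ell=\lceil N^{\epsilon/6}\rceil$. For each $L$ and $\rho$, store $O(\log N)$ independent labelings $f_\rho$. Estimate $D_L(u,v)$ by $\rho-1$, where $\rho$ is the least scale at which some labeling agrees on $u$ and $v$. By~\eqref{eq:f}, with high probability this is an $O(\alpha\log N)$-approximation for all pairs.

Consider two substrings of lengths $m\le m'$. Add $m'-m$ to the distance of their prefixes of length $m$. The sum is a $3$-approximation of their distance. The prefixes are covered by two windows of length $2^{\lfloor\log m\rfloor}$, which costs another factor of $2$ by Proposition~\ref{prop:basic}(c).
\end{proof}

\section{Online approximate pattern matching}\label{sec:online}

We now prove Theorem~\ref{thm:online}. Let $a=\lfloor\log w\rfloor$. Starting from the right end, cut $P$ into pieces of lengths $1,1,2,4,\dots,2^{a-1}$. Cut the remaining $w-2^a$ symbols according to the binary expansion of that number. This gives $O(\log w)$ pieces whose lengths are powers of two. Every piece of length $m\ge2$ is followed in $P$ by at least $m$ symbols.

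At time $t$, place $P$ against the last $w$ symbols of the padded text, and compare each piece with the window opposite to it. By Proposition~\ref{prop:basic}(c), these distances sum to at least $K_t$ and at most $O(\log w)K_t$. By~\eqref{eq:window}, it suffices to approximate each of them within a poly-logarithmic factor and output the sum.

Pieces of constant length are compared exactly. For a longer piece, of length $m$, we start a job at every time $s$ divisible by $m/2$. The job applies Proposition~\ref{prop:block} to the piece and the last $2m$ symbols. It repeats this $O(\log n)$ times and stores the medians for all windows ending between times $s-m$ and $s$. Its work is spread evenly over the next $m/2$ arrivals.

The window needed at time $t$ ends at some time $t'\le t-m$. If $t'\le0$, the window consists of padding and its distance is $m$. Otherwise it is covered by a job that starts before time $t'+m/2$. That job ends before time $t'+m\le t$, so the estimate is available.

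Each piece costs $\log n\cdot(\log w)^{O(1)}$ time per symbol in the worst case. Symbols and estimates are discarded after $O(w)$ arrivals, so the space is $w\log n\cdot(\log w)^{O(1)}$. With enough repetitions each median is wrong with probability at most $n^{-6}$. A union bound over all times and pieces completes the proof. \qed

\end{document}
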